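\documentclass[oneside]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Escaping planes and boundary rigidity in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Michel's boundary rigidity conjecture for smooth simple manifolds
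whose dimension is large compared with a bound on their geometry. We do not
assume closeness to a model metric, a sign of the curvature, a convex
function, analyticity or genericity. The proof also gives lens rigidity for
non-trapping manifolds in which the Morse indices of geodesics are small
compared with the dimension.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

\subsection{Convex functions vs.\ escaping planes: a preliminary discussion}

Let $M$ be a compact Riemannian manifold in which every geodesic reaches the
boundary, and let $K\subset M$ be compact. Think of $K$ as the part of $M$
where the metric has not yet been recovered from boundary measurements. Is
there a point $p\in K$ and a two-dimensional plane at $p$ whose geodesics all
leave $K$ at once and never come back? Measurements along nearby geodesics
would see only the part of $K$ close to $p$, and a plane has enough directions
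to detect every singularity there.

If $M$ carries a strictly convex function and $\dim M\ge3$, one can take for
$p$ its maximum point on $K$. This is the geometric basis of the work of
Uhlmann and Vasy \cite{UV} and of Stefanov, Uhlmann and Vasy \cite{SUV}.
However, even a simple manifold need not carry such a function; see Lam
\cite{Lam}, Amar \cite{Amar} and the references in \cite{Lam}. Amar points out
that his construction can leave only one convex direction at each point of an
embedded sphere. Thus the answer to the question is negative in general.

We show that the obstruction disappears when the dimension is large compared
with the geometry. In that case every $K$ has a point at which a
\emph{random} plane escapes, apart from an error at short distances which can
be dealt with separately. The reason is concentration of measure. A random
walk with geodesic steps departs in typical directions and arrives in
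exponentially rare ones. By Liouville's theorem it therefore spreads too fast
to stay near $K$.

\subsection{Boundary rigidity and lens rigidity}

All manifolds are connected and $C^\infty$. A \emph{region} is a compact
connected set bounded by a smooth hypersurface.

\begin{definition}
A compact Riemannian manifold $M$ is \emph{boundary rigid} if the following
holds. Whenever $M'$ is a compact Riemannian manifold with $\pd M'=\pd M$ and
$d_{M'}=d_M$ on $\pd M\times\pd M$, there is an isometry $M\to M'$ fixing the
boundary.
\end{definition}

Recall that $M$ is \emph{simple} if it is non-trapping, has strictly convex
boundary and has no conjugate points.

\begin{conj}[Michel \cite{Michel}]
Every simple manifold is boundary rigid.
\end{conj}

In dimension two this is a theorem of Pestov and Uhlmann \cite{PU}. In higher
dimensions the known results are of three kinds. The first concerns model
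spaces \cite{Michel,Gromov,BCG} and small perturbations of them. Burago and
Ivanov proved rigidity of almost Euclidean \cite{BI10} and almost hyperbolic
\cite{BI13} regions by showing that they are strict minimal fillings. Ruan
\cite{Ruan} extended this to all negatively curved symmetric spaces, and
Hershko, Soldevilla Estrada and Song \cite{HSS} to thin tubes in simple
manifolds. The second kind is local rigidity near generic simple metrics
\cite{SU05}. The third is rigidity under a strictly convex foliation
\cite{SUV}. Our main result needs none of these assumptions.

Below $|R|\le\Lambda$ means $|R(a,b)c|\le\Lambda$ for all unit vectors
$a,b,c$, and similarly for $\nabla R$. So these are bounds of the same nature
as a bound on the sectional curvature, and they do not become more restrictive
as the dimension grows.

\begin{theorem}\label{t:michel}
For every $\Lambda\ge1$ there is $N$ such that the following holds for all
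$n\ge N$. Let $X$ be a complete simply connected Riemannian $n$-manifold
without conjugate points, with $|R|\le\Lambda$ and $|\nabla R|\le\Lambda$.
Then every region $M\subset X$ with strictly convex boundary and diameter at
most $\Lambda$ is boundary rigid.
\end{theorem}

Every simple manifold is such a region for some $X$ and some $\Lambda$,
because it embeds in a closed manifold with Anosov geodesic flow \cite{CEG}.
Hence Michel's conjecture says that one can take $N=2$.

We obtain Theorem \ref{t:michel} from a statement that allows conjugate
points. Let $M$ and $M'$ be compact manifolds with the same strictly convex
boundary and the same induced metric on it. Identify their inward unit vectors
by means of the tangential components, and likewise the outward ones. The
manifolds have the same \emph{lens data} if corresponding geodesics have the
same length and the same exit vector.

\begin{definition}
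$M$ is \emph{lens rigid} if every $M'$ with the same lens data is isometric to
$M$ by an isometry fixing the boundary.
\end{definition}

\begin{theorem}\label{t:lens}
For every $\Lambda\ge1$ there is $N$ with the following property. Let $X$ be a
complete Riemannian $n$-manifold and $M\subset X$ a region with strictly
convex boundary. Suppose that

\textup{(a)} $|R|\le\Lambda$, $|\nabla R|\le\Lambda$, and the injectivity
radius is at least $1/\Lambda$;

\textup{(b)} every geodesic segment with both ends in the $1$-neighborhood of
$M$ has length at most $\Lambda$;

\textup{(c)} every geodesic segment of length at most $\Lambda+1$ has Morse
index at most $k$.

\noindent If $n\ge N\cdot(k+1)$, then $M$ is lens rigid.
\end{theorem}

No bounds are imposed on the competitor $M'$ in either theorem.

\begin{remark}
For a suitable fixed $\Lambda$ the theorem applies, in every large dimension,
to manifolds with no strictly convex function. Let $X_0$ be an extension, as
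above, of Lam's simple manifold containing a closed minimal surface. One can
take a strictly convex region containing this surface in the warped product
$\R^j\times_{1+\kappa|z|^2}X_0$, with $\kappa>0$ small and independent of $j$.
A closed minimal surface excludes a strictly convex function
\cite[Lemma 2.1]{PSUZ}. We do not use this example.
\end{remark}

\begin{remark}
These theorems do not settle Michel's conjecture in any fixed dimension. The
number $N$ grows very fast with $\Lambda$ and we do not estimate it. Nor do we
prove filling minimality, which is conjectured for simple manifolds in
\cite{BI10,BI13}.
\end{remark}

\subsection{Plan of the proof}

Equal lens data give a conjugacy $\Psi$ between the two geodesic flows. Call a
point known if $\Psi$ is induced near it by an isometry on more than half of
the directions. The majority requirement makes these local isometries agree
with each other. To show that the set $K$ of remaining points is empty we do
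the following.

(i) Find $p\in K$ at which nine tenths of the three-dimensional planes stay
quantitatively away from $K$ outside a small ball.

(ii) Extend the isometry across the small ball along each such plane, using a
saddle-shaped barrier and a local rigidity statement.

(iii) Conclude that $p$ is known, which is a contradiction.

Step (i) is the main new point. It is carried out in Sections
\ref{sec-construction} and \ref{sec-survival}. It uses L\'evy's concentration
inequality and Milman's argument for Dvoretzky's theorem \cite{MS}. Invariance
of the Liouville measure enters in the spirit of Croke \cite{Croke}.

The local statement in (ii) is a variant of the local theorem of \cite{SUV} in
which convexity is required only along a plane. We prove it in Section
\ref{sec-local}. The exponential weight and the use of nearly tangent
geodesics come from \cite{UV}, and the anisotropic scaling from Vasy
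\cite{Vasy}. The treatment of the nonlinearity as a quadratic error follows
\cite{SU05,SU09}. Our gauge is a linearized and localized form of the
projection of \cite{BI10}.

\medskip
\noindent\emph{Note on notation.}
Except in Section \ref{sec-local}, the letters $C$ and $c$ denote positive
constants depending only on $\Lambda$. Our estimates for Jacobi fields and
their variations come from ordinary differential equations and do not involve
$n$. Unit spheres carry their standard probability measures, $\gamma_v$ is the
geodesic with initial velocity $v$, and $\omega_n$ is the volume of the
Euclidean unit $n$-ball.

\section{Proof of the theorems}\label{sec-proof}

Let $(X,g)$ and $M$ satisfy (a)--(c). We deduce the theorems from two
propositions, which are proved in the remaining sections.

\begin{proposition}\label{p:escape}
There is $\ep=\ep(\Lambda)\in(0,1)$ such that for every $r\in(0,1)$ there is
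$N=N(\Lambda,r)$ with the following property. If $n\ge N\cdot(k+1)$, then
every nonempty compact $K\subset M$ contains a point $p$ at which a random
three-dimensional subspace $\Pi\subset T_pX$ satisfies
\begin{equation}\label{e:escape}
 \dist(\exp_pw,K)\ge\ep|w|^2\qquad\text{for all $w\in\Pi$ with $r\le|w|\le\Lambda$}
\end{equation}
with probability at least $0.9$.
\end{proposition}

It is essential that $\ep$ does not depend on $r$.

\begin{proposition}\label{p:local}
Let $g$ and $\tilde g$ be Riemannian metrics near a point $p$, and let
$f=\tilde g-g$. Let $\psi$ be a smooth function with $\psi(p)=0$ and
$d\psi(p)\ne0$ such that $f=0$ on $\{\psi>0\}$. Let $\Pi\subset\ker d\psi(p)$
be a two-dimensional plane on which $\Hess_g\psi$ is positive definite.
Suppose that

1. There is a vector field $V$ near $p$ whose trajectories are unit-speed
$g$-geodesics, with $\Hess_g\psi(V,V)>0$ and $f(V,\cdot)=0$.

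2. For every small $\ell>0$ and every unit vector $v$ close enough to the unit
circle of $\Pi$, the $\tilde g$-geodesic with initial velocity
$\dot\gamma_v(-\ell)$ arrives at $\gamma_v(\ell)$ at time $2\ell$. Here
$\gamma_v$ is a $g$-geodesic.

Then $f=0$ near $p$.
\end{proposition}

Let $M'$ have the same lens data as $M$. At a strictly convex boundary the
lens data determine the Taylor series of the metric in boundary normal
coordinates \cite{LSU,SU09}. Hence $X'=(X\setminus M)\cup M'$ is a smooth
complete Riemannian manifold. Denote its metric by $g'$, and the geodesic
flows of $X$ and $X'$ by $\phi_t$ and $\phi'_t$.

For $v\in UTX$ choose $T$ such that $\phi_{-T}v$ is based outside $M$, which
is possible by (b), and put
$$
 \Psi(v)=\phi'_T\phi_{-T}v .
$$
Since the lens data agree, this does not depend on $T$. The map
$\Psi\colon UTX\to UTX'$ is smooth and injective, commutes with the flows, and
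is the identity over $X\setminus M$. We often use the following observation.

$(*)$ If a map $F$ is a local isometry along a geodesic segment and $\Psi=dF$
at one velocity vector of the segment, then $\Psi=dF$ at all of them.

\begin{definition}
A point $x\in X$ is \emph{known} if there are an isometry $F$ from a
neighborhood of $x$ into $X'$ and a compact set $E\subset UT_xX$ of measure
greater than $1/2$ such that $\Psi=dF$ on a neighborhood of $E$ in $UTX$.
\end{definition}

Any two such sets $E$ intersect, so the germ of $F$ at $x$ is unique. All
points near $x$ are known too, with the same $F$. Thus the points that are not
known form a compact set $K\subset M$, and the germs glue to a local isometry
$F\colon X\setminus K\to X'$ which is the identity outside $M$. By $(*)$, we
have $\Psi(v)=dF(v)$ whenever one of the two geodesic rays determined by $v$
avoids $K$.

\begin{lemma}\label{l:fill}
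Let $r$ be small enough in terms of $\Lambda$ and $\ep$. If $p\in K$ and a
three-dimensional subspace $\Pi\subset T_pX$ satisfies \eqref{e:escape}, then
there is an isometry $F_0$ from a neighborhood of $p$ into $X'$ such that
$\Psi=dF_0$ near the unit sphere of $\Pi$.
\end{lemma}

\begin{proof}
Use normal coordinates $x=(x',x'')\in\Pi\oplus\Pi^\perp$ centered at $p$. For
$|x|\le c$ the metric is within $C|x|^2$ of the Euclidean one, and the
Christoffel symbol, as a bilinear map, has norm at most $C|x|$. Put
$$
 \delta=\frac{\ep r^2}{100},\qquad \theta=\frac{\delta}{10r},\qquad
 \CC=\{|x'|<2r,\ |x''|<\delta\}.
$$
Call a unit vector at a point of $\CC$ \emph{horizontal} if it makes an angle
at most $\theta$ with $\Pi$. Within distance $200r$ of $p$ the direction of a
geodesic changes by at most $Cr^2$, which is much less than $\theta$.

\emph{Step 1.} Let $v$ be horizontal at $x\in\CC$, and let $w$ be its
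$\Pi$-component. We claim that
\begin{equation}\label{e:avoid}
 \gamma_v(t)\notin K\qquad\text{whenever }|x'+tw|\ge r .
\end{equation}
If $|t|\le r^{1/3}$, then $\gamma_v(t)$ is within
$\delta+2\theta|t|+C(r+|t|)^3\le\ep(r+|t|)^2/50$ of the point $x'+tw\in\Pi$.
This point has norm at least $(r+|t|)/5$, so \eqref{e:escape} applies and
gives the claim. If $r^{1/3}\le|t|\le\Lambda$, then $\gamma_v(t)$ is within
$Cr$ of $\exp_p(tw/|w|)$, whose distance from $K$ is at least $\ep r^{2/3}$.
If $|t|>\Lambda$, the claim follows from (b).

In particular, if $|x'|>r$ then one of the two rays determined by $v$ avoids
$K$, and $\Psi(v)=dF(v)$.

\emph{Step 2.} Fix a unit vector $e\in\Pi$. Let $o=\exp_p(-100re)$, and let
$V$ be the gradient of the distance from $o$. On $\CC$ the field $V$ is
horizontal. Define
$$
 F_0=\exp_{F(o)}\circ\, d_oF\circ\exp_o^{-1}\colon\CC\to X',
 \qquad f=F_0^*g'-g .
$$
The Gauss lemma gives $f(V,\cdot)=0$. By \eqref{e:avoid}, the geodesic from
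$x\in\CC$ to $o$ avoids $K$ beyond $o$. Therefore $F_0(x)$ is the base point
of $\Psi(V(x))$. By Step 1 it follows that on $\CC\cap\{|x'|>r\}$ we have
$F_0=F$ and $f=0$, and that $\Psi=dF_0$ on horizontal vectors there.

\emph{Step 3.} Consider the function
$$
 q(x)=\frac{|x'-3re|^2}{r^2}-\frac{25|x''|^2}{\delta^2}.
$$
It has no critical points in $\CC$. For horizontal $v$ we have
$$
 \Hess q(v,v)\ge r^{-2}-Cr/\delta>0 .
$$
We claim that $f=0$ on $\CC\cap\{q>0\}$. The set $\{q\ge0,\ |x'|\le r\}$ is a
compact subset of $\CC$. So if the claim fails, $q$ attains a positive maximum
on $\supp f$ at some point $p_1$. Let $\Pi_1=\Pi\cap\ker dq(p_1)$; this is a
two-dimensional plane.

Along a geodesic tangent to $\Pi_1$ at $p_1$ the function $q$ strictly
increases in both directions until the geodesic reaches
$\CC\cap\{|x'|>r\}$. Hence $F_0$ is a local isometry along both of these arcs,
away from $p_1$. By continuity $dF_0$ is isometric at $p_1$ as well, so $F_0$
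is a diffeomorphism near $p_1$ and $\tilde g=F_0^*g'$ is a metric there. For
small $\ell$ and all $v$ close enough to the unit circle of $\Pi_1$,
observation $(*)$ gives $\Psi=dF_0$ at $\dot\gamma_v(\pm\ell)$. Since $\Psi$
commutes with the flows, condition 2 of Proposition \ref{p:local} holds. That
proposition, with $\psi=q-q(p_1)$, gives $p_1\notin\supp f$. This
contradiction proves the claim.

Finally, a geodesic whose initial vector is near the unit sphere of $\Pi$
stays in $\CC\cap\{q>0\}$ until it reaches $\{|x'|>r\}$. By $(*)$ we have
$\Psi=dF_0$ at its initial vector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lens}]
Take $\ep$ from Proposition \ref{p:escape}, then $r$ from Lemma \ref{l:fill},
and then $N=N(\Lambda,r)$. Suppose that $K\ne\emptyset$, and let $p$ be given
by Proposition \ref{p:escape}.

By Fubini's theorem there is a line in $T_pX$ such that at least $0.9$ of the
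three-dimensional subspaces containing it satisfy \eqref{e:escape}. The unit
vectors of these subspaces form a compact set of measure at least $0.9$. Lemma
\ref{l:fill} gives a germ of an isometry for each subspace. These germs
coincide, because they all agree with $\Psi$ near the common line. So $p$ is
known, a contradiction.

Thus $F\colon X\to X'$ is a local isometry of complete manifolds, hence a
covering, and $\Psi=dF$. Since $\Psi$ is injective and equals the identity
over $X\setminus M$, each point of $X\setminus M$ has exactly one preimage.
Therefore $F$ is an isometry. It maps $M$ onto $M'$ and fixes the boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:michel}]
All geodesics of $X$ are minimizing, so (a)--(c) hold with $k=0$ and with
$\Lambda+2$ in place of $\Lambda$. The region $M$ is simple. A manifold with
the same boundary distances as a simple one is simple and has the same lens
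data; see \cite{Michel} and \cite[\S1.2]{BI13}. Now apply Theorem
\ref{t:lens}.
\end{proof}

\section{Local computations}\label{sec-local}

In this section we prove Proposition \ref{p:local}. Constants may depend on
all the data, but not on the small parameter $h$. Suppose that
$p\in\supp f$. We blow up near a point where a weighted norm of $f$ is
maximal, and obtain a nonzero solution of a linear problem that has none.

\subsection{Set-up and notation}

Subtracting from $\psi$ a small multiple of the squared distance to $p$, we
may assume that $p$ is the only point of $\supp f$ with $\psi\ge0$. Choose
coordinates $z=(x,y)\in\R^{n-1}\times\R$ centered at $p$ with $y=\psi$. Write
$|f|_{j,t}$ for the $C^j$ norm of $f$ on $\{y\ge t\}$.

Fix a small $\ell$ and a symmetric neighborhood $\NN$ of the unit circle of
$\Pi$ in the unit tangent bundle. We choose them so that for $v\in\NN$
condition 2 holds, $(y\circ\gamma_v)''\ge c$ on $[-\ell,\ell]$, and
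$y(\gamma_v(\pm\ell))\ge c$. For a positive multiple $v$ of a vector in $\NN$,
put
$$
 u(v)=\int_{-\ell/|v|}^0f(\dot\gamma_v,\dot\gamma_v)\,ds,\qquad
 If(v)=u(v)+u(-v).
$$

\begin{lemma}\label{l:quadratic}
Let $v\in\NN$ and suppose that $\gamma_v([-\ell,\ell])\subset\{y\ge t+h\}$. If
$\mu=|f|_{1,t}\le ch$, then $|If(v)|\le C\mu^2$.
\end{lemma}

\begin{proof}
Let $\gamma=\gamma_v$ and let $\tilde\gamma$ be the $\tilde g$-geodesic from
condition 2. As long as $\tilde\gamma$ stays in $\{y\ge t\}$, it is
$C\mu$-close to $\gamma$ in $C^1$. Hence it does stay there. The two curves
have the same endpoints, so the first variation formula gives
$\int g(\dot{\tilde\gamma},\dot{\tilde\gamma})=2\ell+O(\mu^2)$. Therefore
$$
 2\ell=\int\tilde g(\dot{\tilde\gamma},\dot{\tilde\gamma})
 =2\ell+\int f(\dot\gamma,\dot\gamma)+O(\mu^2). \qedhere
$$
\end{proof}

Let $D$ be the linear map $(x,y)\mapsto(\sqrt h\,x,hy)$. Choose a symmetric
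open neighborhood $\OO\subset S^{n-1}$ of the Euclidean unit circle of $\Pi$
such that, at all points near $p$, the vectors $DW$ with $W\in\OO$ and $h\le1$
are multiples of vectors in $\NN$. Choose a connected open set $\PP$ of
two-dimensional planes in $\R^n$, containing $\Pi$, such that each of them
projects to a plane in $\{y=0\}$ whose unit circle lies in $\OO$. Finally, fix
a smooth even function $\beta\ge0$ on $S^{n-1}$ which is positive on the unit
circle of $\Pi$ and is supported in $\OO$ and in the union of the planes
of~$\PP$.

Define a one-form $P$ near $p$, depending on $h$, by
\begin{equation}\label{e:gauge}
 \int\beta(W)\,\big(u(z,DW)-P_z(DW)\big)\,W\,dW=0 ,
\end{equation}
and put $f_h=f-d^sP$, where $d^s$ is the symmetrized covariant derivative.

A geodesic leaving $z$ in the direction $DW$ satisfies, in arclength,
\begin{equation}\label{e:parabola}
 y(t)\ge y(0)-Ch+ct^2 .
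\end{equation}
Hence $P=0$ on $\{y>Ch\}$. Also, the part of $\supp P$ in $\{y\ge-\delta\}$
shrinks to $p$ as $\delta,h\to0$. So for a small fixed $\delta_0$ we may
regard $f$, $P$ and $f_h$ as compactly supported tensors on the half-space
$\{y\ge-2\delta_0\}$.

\begin{lemma}\label{l:gauge}
For $t\ge-\delta_0-h$ we have
$$
 |f_h|_{j,t}\le C_jh^{-1/2}|f|_{j+1,t-Ch}\qquad\text{and}\qquad
 |f|_{1,t}\le C|f_h|_{3,t}.
$$
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{e:gauge} and \eqref{e:parabola}. For
the second, $f(V,\cdot)=0$ gives, for any vector $J$,
$$
 V(P(V))=-f_h(V,V),\qquad
 (\nabla_VP)(J)+J(P(V))-P(\nabla_JV)=-2f_h(V,J).
$$
Starting from a given point, follow the trajectory of $V$ in a direction in
which $y$ does not decrease. By strict convexity it enters $\{y>c\}$, where
$P=0$. Integrating the first equation along it bounds three derivatives of
$P(V)$ by $C|f_h|_{3,t}$. The second equation then bounds two derivatives of
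$P$, and $f=f_h+d^sP$.
\end{proof}

\subsection{Choosing a point}

Let $\|f_h\|_z$ be the $L^2$ norm on $[-1,1]^n$ of the pull-back of $f_h$ by
the map $Z\mapsto z+DZ$. Let $z_h=(x_h,y_h)$ maximize $e^{y/h}\|f_h\|_z$ over
$\{y\ge-\delta_0\}$, and put $a=\|f_h\|_{z_h}$.

Every $C^j$ norm of $f_h$ is $O(h^{-1/2})$. Interpolation between $L^2$ and
$C^j$ on the cube, with $j$ large, therefore bounds three derivatives of $f_h$
at $z$ by $h^{-C}\|f_h\|_z^{0.9}$. With Lemma \ref{l:gauge} this gives
\begin{equation}\label{e:profile}
 |f|_{1,t}\le h^{-C}\big(a\,e^{(y_h-t)/h}\big)^{0.9},\qquad t\ge-\delta_0 .
\end{equation}

\begin{lemma}\label{l:small}
We have $a>0$. As $h\to0$, we have $z_h\to p$ and $a=O(h^m)$ for every $m$.
\end{lemma}

\begin{proof}
For every $\delta>0$ the number $|f|_{1,-\delta}$ is positive, while $a$ is
bounded by a power of $1/h$. So \eqref{e:profile} forces $a>0$, and
$y_h\ge-2\delta$ for small $h$. Thus $z_h\to p$.

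By \eqref{e:profile}, $f=O(h^\infty)$ on $\{y\ge y_h+\sqrt h\}$. Since $f$ is
a fixed smooth tensor, interpolation gives the same for all its derivatives.
Taylor's formula extends this to $\{y\ge y_h-\sqrt h\}$. Now $a=O(h^\infty)$
by the first inequality of Lemma \ref{l:gauge}.
\end{proof}

\subsection{The blow-up}

Use the coordinates $Z=(\xi,\eta)$ given by $z=z_h+DZ$, and let $F_h$ be
$f_h/a$ written in them. By the choice of $z_h$,
\begin{equation}\label{e:decay}
 \|F_h\|_{L^2(Z+[-1,1]^n)}\le e^{-\eta},\qquad\text{with equality at }Z=0 .
\end{equation}
In these coordinates the Levi-Civita connection of $g$ converges, smoothly on
compact sets, to the connection whose geodesics are given by
\begin{equation}\label{e:model}
 \ddot\xi=0,\qquad \ddot\eta=Q(\dot\xi,\dot\xi),
\end{equation}
where $Q$ is the restriction of $\Hess\psi(p)$ to $\{y=0\}$.

For $b\in C_c^\infty(\OO)$ define
$$
 T_bF(Z)=\int b(W)\int_{-\ell/|DW|}^0F(\dot\gamma,\dot\gamma)\,ds\,dW,
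$$
where $\gamma$ is the rescaled geodesic with $\gamma(0)=Z$ and
$\dot\gamma(0)=W$. Note that $F_h$ and $P$ vanish near the far end of
$\gamma$, so the inner integral for $F_h$ equals $(u-P)(z,DW)/a$. Hence
\eqref{e:gauge} says that
\begin{equation}\label{e:odd}
 T_bF_h=0\qquad\text{if $b$ is $\beta$ times a linear function.}
\end{equation}

If $b$ is even, then $2T_bF_h=a^{-1}\int b(W)\,If(z,DW)\,dW$. For bounded $Z$,
Lemma \ref{l:quadratic} together with \eqref{e:parabola} and \eqref{e:profile}
gives $If(z,DW)=O(h^{-C}a^{1.8})$. All derivatives of $If$ are bounded, so by
interpolation each $Z$-derivative of this function is $O(h^{-C}a^{1.5})$. By
Lemma \ref{l:small},
\begin{equation}\label{e:even}
 T_bF_h\to0\ \text{ in }C^\infty_{loc}\qquad\text{if $b$ is even.}
\end{equation}

\begin{lemma}\label{l:compact}
A subsequence of $F_h$ converges in $C^\infty_{loc}$ to a tensor $F\ne0$ on
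$\R^n$, each derivative of which is $O(e^{-\eta})$. For the geodesics
\eqref{e:model}, with the inner integral taken over $(-\infty,0]$, we have
$T_bF=0$ for all $b$ as in \eqref{e:odd} and \eqref{e:even}.
\end{lemma}

\begin{proof}
By a smooth cut-off in $s$, split $T_b$ into a near part, where $|s|\le2$, and
a far part, where $|s|\ge1$.

First consider the far part. In the original coordinates, the map
$(z,w)\mapsto(z,\exp_zw)$ is a diffeomorphism near the zero section. Its
differential is within $O(|w|)$ of that of $(z,w)\mapsto(z,z+w)$. Conjugation
by $D$ multiplies first derivatives by at most $h^{-1/2}$ and leaves higher
derivatives bounded. Since $|w|\le C\sqrt h\,|s|$, all derivatives of the
rescaled map and of its inverse are $O(|s|)$. So the far part has a smooth
kernel, each derivative of which is bounded by a power of $|s|$, uniformly in
$h$. By \eqref{e:parabola}, the point $\gamma(s)$ has height at least
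$\eta-C+cs^2$. Thus \eqref{e:decay} bounds each derivative of the far part of
$T_bF_h$ by $Ce^{-\eta}$, and the contribution of large $|s|$ is uniformly
small.

The kernel of the near part is $|Z-Z'|^{1-n}$ times a smooth function of $Z$,
$|Z-Z'|$ and the direction of $Z-Z'$. This function converges smoothly as
$h\to0$. So the near parts form a convergent family of pseudodifferential
operators of order $-1$, with principal symbol
$$
 \sigma_b(\zeta)A=\int b(W)\,\frac{A(W,W)}{i\zeta\cdot W+0}\,dW .
$$
Let $b$ range over the products of $\beta$ with quadratic and with linear
forms. We claim that this finite system has injective symbol.

Suppose that $\sigma_b(\zeta)A=0$ for all such $b$, where $\zeta\ne0$. For
even $b$ the symbol is $\pi\int bA\,\delta(\zeta\cdot W)\,dW$. Taking
$b=\beta\bar A$ shows that $A$ vanishes on
$\{\zeta\cdot W=0,\ \beta>0\}$. This is a relatively open subset of a great
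sphere, and it is nonempty because $\dim\Pi=2$. Hence
$A(W,W)=(\zeta\cdot W)L(W)$ with $L$ linear. Taking $b=\beta\bar L$ gives
$\int\beta|L|^2=0$, so $A=0$.

The local elliptic estimate, combined with \eqref{e:decay}, \eqref{e:odd} and
\eqref{e:even}, now bounds $F_h$ in every $H^j_{loc}$. A subsequence converges
to some $F$, which is nonzero by \eqref{e:decay} and satisfies the limiting
equations. The limiting operators commute with translations, so the same
estimate, applied to $F$ near each point, gives the stated decay.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}]
Let $U(Z,W)=\int_{-\infty}^0F(\dot\gamma,\dot\gamma)\,ds$ along the geodesics
\eqref{e:model}. The equations with even $b$ say that $F$ integrates to zero
over every geodesic whose direction at some point lies in $\OO$. This includes
every geodesic for which the direction of $(\dot\xi,0)$ lies in $\OO$: consider
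its lowest point.

Fix a point and translate it to the origin. In the coordinates
$(\xi,\eta-Q(\xi,\xi)/2)$ geodesics are straight lines. On a plane from $\PP$
the function $\eta$ has positive definite quadratic part. So the restriction
of $F$ to this plane is a Schwartz tensor with zero integral over every line.

On this plane $U(\cdot,W)$ is then a Schwartz function, and its Fourier
transform satisfies
$$
 i(\zeta\cdot W)\,\hat U(\zeta,W)=\hat F(\zeta)(W,W).
$$
The quadratic form on the right vanishes when $\zeta\cdot W=0$, so it is
divisible by $\zeta\cdot W$. Hence $U(0,\cdot)$ is linear on each plane
of~$\PP$.

It follows that the Hessian of $U(0,\cdot)$ at a nonzero vector of such a
plane vanishes on an open set of directions, and so it is zero. Thus
$U(0,\cdot)$ is linear on the connected open cone swept out by these planes.
This cone contains $\supp\beta$, and the equations from \eqref{e:odd} show
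that the linear function is zero.

We have proved that $U(Z,W)=0$ for all $Z$ and an open set of $W$. The
derivative of $U$ along the geodesic flow is $F(W,W)$, so $F=0$. This
contradicts Lemma \ref{l:compact}.
\end{proof}

\section{The construction}\label{sec-construction}

We return to $X$ and $M$ as in Theorem \ref{t:lens}. We prove Proposition
\ref{p:escape} by constructing a Lipschitz function that decreases along most
geodesics issuing from any point of $M$.

Put $\chi=\max\{0,1-\dist(\cdot,M)\}$. For $0<t\le\Lambda$ and a function
$\varphi$ on $X$, define
$$
 S_t\varphi(x)=\int_{UT_xX}\varphi(\exp_xtv)\,dv,\qquad
 T_t\varphi=e^{-t^2(1-\chi)}S_t\varphi .
$$
A \emph{word} is a finite sequence $w=(t_1,\dots,t_m)$ of numbers in
$(0,\Lambda]$. Put
$$
 |w|=\sum t_i^2,\qquad G_w=T_{t_1}\cdots T_{t_m}1 .
$$
For the empty word, $G_w=1$.

Equivalently, consider the random walk $x_0=x$,
$x_i=\exp_{x_{i-1}}(t_iv_i)$, where $v_i$ is a random unit vector at
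$x_{i-1}$. Then
\begin{equation}\label{e:walk}
 G_w(x)=\mathbb E\exp\Big(-\sum t_i^2\big(1-\chi(x_{i-1})\big)\Big).
\end{equation}
This is the probability of survival for a walk that may be killed when it is
outside $M$.

\begin{lemma}\label{l:lip}
$0\le G_w\le1$, and $G_w$ is $e^{C|w|}$-Lipschitz.
\end{lemma}

\begin{proof}
A Jacobi field with $J'(0)=0$ satisfies $|J(t)|\le(1+Ct^2)|J(0)|$ for
$t\le\Lambda$. Comparing directions at nearby points by parallel transport, we
see that $S_t$ multiplies Lipschitz constants by at most $1+Ct^2$. The factor
$e^{-t^2(1-\chi)}$ is at most $1$ and is $t^2$-Lipschitz. The lemma follows by
induction.
\end{proof}

The next proposition is proved in Section \ref{sec-survival}.

\begin{proposition}\label{p:survival}
There is $B=B(\Lambda)$ such that for every finite set
$\TT\subset(0,\Lambda]$ there is $N=N(\Lambda,\TT)$ with the following
property. If $n\ge N\cdot(k+1)$, then $G_w\le3/4$ on $X$ for every word $w$
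with letters in $\TT$ and $B\le|w|\le B+\Lambda^2$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{p:escape}]
Put $\alpha=\frac1{10(B+\Lambda^2)}$ and $H_w=e^{\alpha|w|}G_w$. By Lemma
\ref{l:lip}, all $H_w$ with $|w|<B$ are $L$-Lipschitz for some
$L=L(\Lambda)\ge1$. Let $\ep=\alpha/(8L)$.

Given $r$, choose a finite set $\TT\subset[r,\Lambda]$ such that every
$t\in[r,\Lambda]$ lies within $\ep r^2$ below an element of $\TT$. There are
finitely many words with letters in $\TT$ and $|w|<B$. Let $H$ be the maximum
of $H_w$ over these words. It is $L$-Lipschitz, and $H\ge1$ because of the
empty word.

Let $w$ be one of these words and $t\in\TT$, and let $tw$ be the word obtained
by putting $t$ in front of $w$. Then $H_{tw}\le H$. Indeed, either $|tw|<B$,
or $H_{tw}\le\frac34e^{1/10}<1$ by Proposition \ref{p:survival}. Since
$\chi=1$ on $M$, it follows that on $M$
\begin{equation}\label{e:drop}
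 S_tH_w=e^{-\alpha t^2}H_{tw}\le e^{-\alpha t^2}H\le H-\alpha t^2/2 .
\end{equation}

Let $p$ be a minimum point of $H$ on $K$. The functions
$v\mapsto H_w(\exp_ptv)$ on $UT_pX$ are $CL$-Lipschitz, so their variances are
at most $CL^2/n$. Their number depends only on $\Lambda$ and $r$. Regard $\Pi$
as the image of $\R^3$ under a random isometric embedding, and apply
Chebyshev's inequality at each point of a sufficiently fine finite net in
$S^2$. For large $n$ we find that, with probability at least $0.9$, each of
these functions is within $\alpha r^2/8$ of its mean $S_tH_w(p)$ on the whole
unit sphere of $\Pi$.

For such $\Pi$, every unit $v\in\Pi$ and every $t\in\TT$, \eqref{e:drop} gives
$$
 H(\exp_ptv)\le H(p)-\tfrac38\alpha t^2 .
$$
Since $H\ge H(p)$ on $K$, we get $\dist(\exp_ptv,K)\ge3\ep t^2$. By the choice
of $\TT$ this implies \eqref{e:escape}.
\end{proof}

\section{Estimating the survival probability}\label{sec-survival}

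It remains to prove Proposition \ref{p:survival}. We show that the starting
points from which survival is likely form a set of very small volume, and that
a walk from any point spreads enough to miss this set.

In this section all words have letters in $\TT$. The phrase ``for large $n$''
allows dependence on $\Lambda$, on $\TT$ and on the number $m$ of letters. The
constants $C$ and $c$ still depend only on $\Lambda$. We use L\'evy's
inequality \cite{MS} in the following form: an odd $C$-Lipschitz function on
$S^{n-1}$ is at least $\delta$ on a set of measure at most
$e^{-cn\delta^2}$.

\begin{lemma}\label{l:volume}
Let $w$ have $m$ letters and $|w|>4$. For large $n$,
$$
 \vol\{G_w\ge1/4\}\le10\cdot2^m\,C^n\omega_n\,e^{-cn|w|}.
$$
\end{lemma}

\begin{proof}
For $v\in UTX$ put
$$
 \tau(v)=\int_0^{2\Lambda}\big(\chi(\gamma_v(-s))-\chi(\gamma_v(s))\big)\,ds .
$$
On each unit sphere $\tau$ is odd and $C$-Lipschitz. Suppose that $\chi>1/2$
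at the base point of $v$. By (b), the function $\chi\circ\gamma_v$ vanishes
outside $[-\Lambda,\Lambda]$. Hence for $0\le t\le\Lambda$
\begin{equation}\label{e:clock}
 \tau(\phi_tv)-\tau(v)=2\int_0^t\chi(\gamma_v(s))\,ds\ge\frac t{8\Lambda}.
\end{equation}

Call the $i$th step of the walk \emph{inner} if $\chi(x_{i-1})>1/2$. Consider
the event $\mathcal A$ that the sum of $t_i^2$ over the other steps is less
than $4$ and that $|\tau(v_i)|\le t_i/(16\Lambda)$ for all $i$. If
$G_w(x)\ge1/4$, then by \eqref{e:walk} the first condition has probability at
least $1/4-e^{-2}>0.11$. By L\'evy's inequality the second has probability at
least $0.99$ for large $n$. So $\mathbb P_x(\mathcal A)\ge0.1$, and it suffices
to bound $\int_X\mathbb P_x(\mathcal A)\,d\vol(x)$.

Fix the set of inner steps, for which there are at most $2^m$ choices. Start
the walk with the measure $\vol$, and at each step discard the trajectories
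that violate this choice or the bound on $\tau$. Since the geodesic flow
preserves the Liouville measure, no step increases the supremum of the density
of the walk with respect to $\vol$.

By \eqref{e:clock}, an inner step arrives with $\tau\ge t_i/(16\Lambda)$. Such
vectors form a set of measure at most $e^{-cnt_i^2}$ in each unit sphere. So
an inner step multiplies the bound on the density by $e^{-cnt_i^2}$, and after
the last inner step the density is at most $e^{-cn(|w|-4)}$. At that moment
the walk is within $\Lambda$ of $\{\chi>0\}$, a set of diameter at most
$\Lambda$ by (b). By Bishop's inequality the available volume is at most
$C^n\omega_n$. The lemma follows.
\end{proof}

The bound in the next lemma does not depend on the lengths of the steps. This
is why $B$ does not depend on $\TT$.

\begin{lemma}\label{l:spread}
There is $s=s(\Lambda)\in(0,1)$ with the following property. Let
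$w=(t_1,\dots,t_m)$ satisfy $|w|\ge s^2>|w|-t_m^2$, and let $x_0\in X$. For
large $n$ there is an event $\mathcal E$ of probability at least $7/8$ such
that
$$
 \mathbb P\big(\mathcal E\text{ and }x_m\in B(z,\rho)\big)\le C^n\rho^{\,n-k-2}
$$
for all $z\in X$ and all $\rho\le s/10$.
\end{lemma}

\begin{proof}
Write $d_z=d(z,\cdot)$. Choose $s$ so small that on every ball $B(z,3s)$ the
function $d_z^2/2$ is smooth, with Hessian between $\frac34g$ and $\frac54g$.

\emph{Case 1: $t_m\le s$.} Then all steps are at most $s$, and $|w|\le2s^2$.
Let $\mathcal E=\{d(x_0,x_m)\ge s/2\}$. For large $n$, with probability at
least $7/8$ every $v_i$ is so nearly orthogonal to the gradient of $d_{x_0}$
that the $i$th step increases $d_{x_0}^2$ by an amount between $t_i^2/2$ and
$3t_i^2/2$. (Inductively, the walk then stays in $B(x_0,3s)$.) Hence
$\mathbb P(\mathcal E)\ge7/8$.

We claim that for $t\le s$
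\begin{equation}\label{e:green}
 S_t(d_z^{2-n})\le e^{Cnt^2}d_z^{2-n}+s^{2-n}.
\end{equation}
This is clear at points where $d_z\ge2s$. Otherwise, consider a unit-speed
geodesic $\gamma$ from the given point, and put
$$
 \lambda=\tfrac12d_z^2\circ\gamma,\qquad \nu=2\lambda-\dot\lambda^2\ge0 .
$$
Hessian comparison gives $\ddot\lambda=1+O(\nu)$. Hence
$\dot\nu=2\dot\lambda(1-\ddot\lambda)=O(\nu)$, and so $\nu\le C\nu(0)$.
Therefore
$$
 2\lambda(t)\ge E^2-C\nu(0)t^2,\qquad\text{where }
 E^2=2\lambda(0)+2\dot\lambda(0)t+t^2 .
$$
Here $E$ is the corresponding Euclidean distance, and $E^2\ge\nu(0)$. Thus
$d_z(\gamma(t))^2\ge(1-Ct^2)E^2$. We may assume that $Cs^2\le1/2$. The mean of
$E^{2-n}$ over all directions is at most $d_z(\gamma(0))^{2-n}$, because the
Newtonian potential is superharmonic. This proves \eqref{e:green}.

If the probability in the lemma is nonzero, then $d(x_0,z)\ge s/4$. Iterating
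\eqref{e:green}, we get for $n\ge m$
$$
 \mathbb P\big(x_m\in B(z,\rho)\big)\le\rho^{n-2}\,\mathbb E\,d_z(x_m)^{2-n}
 \le\rho^{n-2}e^{Cn}\big((s/4)^{2-n}+ms^{2-n}\big)\le C^n\rho^{n-2}.
$$

\emph{Case 2: $t=t_m>s$.} Let $\mathcal E$ be the sure event. Condition on
$x=x_{m-1}$ and consider the map $\Phi(v)=\exp_x(tv)$ on $UT_xX$.

First we show that $d\Phi$ has at most $k$ singular values below a small
constant $c_1=c_1(\Lambda)$. Suppose not. Then along some $\gamma_v$ there is
a $(k+1)$-dimensional space of normal Jacobi fields with $J(0)=0$ and
$|J(t)|\le c_1|J'(0)|$. Normalize $|J'(0)|=1$. The Jacobi flow is uniformly
bi-Lipschitz, so $|J'(t)|\ge c$.

In a parallel frame, let $Y(\sigma)=J(\sigma)-\frac\sigma tJ(t)$ on $[0,t]$
and $Y=0$ on $[t,t+1]$. Let $Y_1$ be the piecewise linear field that vanishes
at $0$ and $t+1$ and equals $J'(t)$ at $t$. The index form on $[0,t+1]$
satisfies
$$
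 I(Y,Y)=O(c_1),\qquad I(Y,Y_1)=|J'(t)|^2+O(c_1),\qquad I(Y_1,Y_1)\le C .
$$
So $I(Y-\kappa Y_1,Y-\kappa Y_1)<0$ if we choose first $\kappa$ and then $c_1$
small. These fields depend linearly on $J$, which contradicts (c).

By (a), the second derivatives of $\Phi$ are bounded by $C$. Cover the sphere
by $C^n$ caps whose radius is a small constant. On each cap, in normal
coordinates on the sphere and on $X$, the differential of $\Phi$ varies by at
most $c_1/2$. Hence there is a subspace of dimension $j=n-1-k$ such that
$\Phi$ multiplies distances by at least $c_1/2$ on every slice parallel to it.
The preimage of $B(z,\rho)$ meets each slice in a set of diameter at most
$C\rho$. By Fubini's theorem and the inequality
$\omega_j\omega_k\le2^n\omega_{n-1}$, this preimage has measure at most
$C^n\rho^{\,j}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:survival}]
Let $B>\Lambda^2+5$ be a constant to be chosen, and let
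$B\le|w|\le B+\Lambda^2$. The number $m$ of letters of $w$ is bounded in terms
of $B$, $\Lambda$ and $\TT$. Write $w=w_1w_2$, where $w_1$ is the shortest
initial part with $|w_1|\ge s^2$. Then $|w_2|\ge B-\Lambda^2-1$. If $x_*$ is
the position of the walk after $w_1$, then \eqref{e:walk} gives
$$
 G_w(x_0)\le\mathbb E\,G_{w_2}(x_*)\le\tfrac12+\mathbb P(x_*\in A),
 \qquad A=\{G_{w_2}\ge1/2\}.
$$

By Lemma \ref{l:lip} there is $\rho=\rho(\Lambda,B)\le s/10$ such that
$G_{w_2}\ge1/4$ on the $\rho$-neighborhood of $A$. Take a maximal
$\rho$-separated subset of $A$. The balls of radius $\rho/2$ about its points
are disjoint, and each has volume at least $\omega_n(\rho/4)^n$. So Lemma
\ref{l:volume} bounds the number of these points. The balls of radius $\rho$
about them cover $A$, and Lemma \ref{l:spread} gives
$$
 \mathbb P(x_*\in A)\le\tfrac18+10\cdot2^m\big(Ce^{-cB}\big)^n\rho^{-k-2}.
$$
The constants $C$ and $c$ here do not depend on $B$, $\rho$ or $\TT$. Choose
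$B$ so that $Ce^{-cB}\le1/2$; this also fixes $\rho$. If $n\ge N\cdot(k+1)$
with $N$ large in terms of $\Lambda$ and $\TT$, the last term is at most
$1/8$. Thus $G_w(x_0)\le3/4$.
\end{proof}

This completes the proofs of Proposition \ref{p:escape} and of the theorems.

\begin{thebibliography}{00}

\bibitem{Amar} S. Amar,
\emph{A simple manifold with no convex foliation in three dimensions and
above}, arXiv:2611.39351.

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot,
\emph{Entropies et rigidit\'es des espaces localement sym\'etriques de
courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995),
731--799.

\bibitem{BI10} D. Burago and S. Ivanov,
\emph{Boundary rigidity and filling volume minimality of metrics close to a
flat one}, Ann. of Math. (2) \textbf{171} (2010), 1183--1211.

\bibitem{BI13} D. Burago and S. Ivanov,
\emph{Area minimizers and boundary rigidity of almost hyperbolic metrics},
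Duke Math. J. \textbf{162} (2013), 1205--1248.

\bibitem{CEG} D. Chen, A. Erchenko and A. Gogolev,
\emph{Riemannian Anosov extension and applications},
J. \'Ec. polytech. Math. \textbf{10} (2023), 945--987.

\bibitem{Croke} C. Croke,
\emph{Some isoperimetric inequalities and eigenvalue estimates},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{13} (1980), 419--435.

\bibitem{Gromov} M. Gromov,
\emph{Filling Riemannian manifolds}, J. Diff. Geom. \textbf{18} (1983),
1--147.

\bibitem{HSS} T. Hershko, L. Soldevilla Estrada and A. Song,
\emph{Boundary rigidity of thin bands}, arXiv:2612.17035.

\bibitem{Lam} K. Lam,
\emph{Simple manifolds need not admit strictly convex foliations},
arXiv:2611.39358.

\bibitem{LSU} M. Lassas, V. Sharafutdinov and G. Uhlmann,
\emph{Semiglobal boundary rigidity for Riemannian metrics},
Math. Ann. \textbf{325} (2003), 767--793.

\bibitem{Michel} R. Michel,
\emph{Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques},
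Invent. Math. \textbf{65} (1981), 71--83.

\bibitem{MS} V. Milman and G. Schechtman,
\emph{Asymptotic theory of finite dimensional normed spaces},
Lecture Notes in Math. 1200, Springer, 1986.

\bibitem{PSUZ} G. Paternain, M. Salo, G. Uhlmann and H. Zhou,
\emph{The geodesic X-ray transform with matrix weights},
Amer. J. Math. \textbf{141} (2019), 1707--1750.

\bibitem{PU} L. Pestov and G. Uhlmann,
\emph{Two dimensional compact simple Riemannian manifolds are boundary
distance rigid}, Ann. of Math. (2) \textbf{161} (2005), 1093--1110.

\bibitem{Ruan} Y. Ruan,
\emph{Filling volume minimality and boundary rigidity of metrics close to a
negatively curved symmetric metric}, arXiv:2201.09175.

\bibitem{SU05} P. Stefanov and G. Uhlmann,
\emph{Boundary rigidity and stability for generic simple metrics},
J. Amer. Math. Soc. \textbf{18} (2005), 975--1003.

\bibitem{SU09} P. Stefanov and G. Uhlmann,
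\emph{Local lens rigidity with incomplete data for a class of non-simple
Riemannian manifolds}, J. Diff. Geom. \textbf{82} (2009), 383--409.

\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy,
\emph{Local and global boundary rigidity and the geodesic X-ray transform in
the normal gauge}, Ann. of Math. (2) \textbf{194} (2021), 1--95.

\bibitem{UV} G. Uhlmann and A. Vasy,
\emph{The inverse problem for the local geodesic ray transform},
Invent. Math. \textbf{205} (2016), 83--120.

\bibitem{Vasy} A. Vasy,
\emph{A semiclassical approach to geometric X-ray transforms in the presence
of convexity}, arXiv:2012.14307.

\end{thebibliography}

\end{document}
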